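\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1.}\ }
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\dep}{\mathrm{dp}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
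\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\begin{document}

\title[Galois characterization of complete local rings]{Galois characterization of complete local rings of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a complete normal local domain of characteristic $p>0$ and of dimension at least two with finite residue field is determined, functorially and up to perfection, by the absolute Galois group of its fraction field. This is the analogue of the theorems of Neukirch, Uchida and Pop for fields such as $\bF_q((X_1,\dotsc,X_n))$ with $n\ge 2$.
\end{abstract}
\thanks{2020 {\it Mathematics Subject Classification}: 12F10, 11G45, 13A35}
\maketitle

\section{Introduction}
Let $A$ be a complete noetherian normal local domain of characteristic $p>0$ whose residue field is finite, for instance $\bF_q[[X_1,\dotsc,X_n]]$. Put $K:=\Frac(A)$, fix an algebraic closure $\ol K$, and put $G_K:=\Aut(\ol K/K)$. We write $A^+$ for the integral closure of $A$ in $\ol K$, and $A^{\perf}\subset A^+$ for the perfection of $A$. The class field theory of $K$ describes the abelian quotients of $G_K$ in terms of $A$. This paper goes in the opposite direction and recovers $A$ from $G_K$. The group $G_K$ is insensitive to purely inseparable extensions and commutes with the Frobenius map $F$, so one can at best recover $A^{\perf}$, and only up to powers of $F$. Our main result says that nothing else is lost.

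\begin{thm}\label{main}
Let $A_1$ and $A_2$ be rings as above with fraction fields $K_1$ and $K_2$, and assume $\dim(A_1)\ge 2$. For every isomorphism of profinite groups $\Phi:G_{K_1}\to G_{K_2}$ there is an isomorphism of fields $\sigma:\ol K_1\to\ol K_2$ such that
\[ \Phi(\gamma)=\sigma\gamma\sigma^{-1}\qquad\text{for all }\gamma\in G_{K_1}. \]
It is unique up to integral powers of $F$, and it maps $A_1^+$ onto $A_2^+$ and $A_1^{\perf}$ onto $A_2^{\perf}$.
\end{thm}

\noindent
The essential case is that of dimension two. The difficulty is that the principal units of $A$ are divisible by every prime $\ell\ne p$. Kummer theory therefore sees little more than the divisor of a function, and this does not determine the divisor of a sum. The key to the proof is the family of Galois modules
\begin{equation}\label{Mq}
M_q(g):=\{y\in\ol K \mid gy^q=y\}\qquad (g\in K^{\perf},\ g\ne0,\ q=p^r)
\end{equation}
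and of the groups $\Sigma_q(g)\subset H^1(K,M_q(g))$ of classes which are unramified at all primes of height one. We will show that the behaviour of $\Sigma_q(g)$ as $q\to\infty$ decides whether an element $c\in A^+$ belongs to an ideal $(a,b)A^+$ (see Lemma \ref{key} and Corollary \ref{member} below). Projective geometry then gives an isomorphism between the completions of $A_1^+$ and $A_2^+$, and Baire's theorem shows that it is algebraic (\S\ref{sec5}). To use the groups $\Sigma_q(g)$ we have to know that $\Phi$ preserves inertia groups, which we prove in \S\ref{sec3} by studying compact families of Artin--Schreier classes. The general case follows by induction on the dimension (\S\ref{sec6}).

\bigskip
Let us place Theorem \ref{main} among the known results. The class field theory of $K$ is due to Saito \cite{saito} in dimension two. For regular rings of higher dimension it is due to Sato \cite{sato} for the $\ell$-part, granting the surjectivity of Galois symbols, and to Matsumi for the $p$-part (see \cite{sato}, \S1). For global fields, class field theory led to the theorems of Neukirch \cite{neukirch} and Uchida \cite{uchida1}, \cite{uchida2} that the absolute Galois group determines the field, and Pop \cite{pop1}, \cite{pop2} extended these to infinite finitely generated fields. In their usual form, our result reads as follows.

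\begin{cor}\label{maincor}
For $A_1$ and $A_2$ as in Theorem {\rm\ref{main}}, the natural map
\[ \Isom(A_1^{\perf},A_2^{\perf})/F^{\bZ}\lra \Isom(G_{K_1},G_{K_2})/\mathrm{Inn}(G_{K_2}) \]
is bijective. In particular, $\mathrm{Out}(G_K)\simeq\Aut(A^{\perf})/F^{\bZ}$ if $\dim(A)\ge2$.
\end{cor}

\noindent
Here surjectivity is the existence of $\sigma$, and injectivity is its uniqueness. The statement is false in dimension one, where one has to add the ramification filtration to the Galois group (Abrashkin \cite{abrashkin}). In contrast with \cite{sato}, we allow arbitrary normal singularities, but we need $A$ to be complete and not merely henselian.

Several ideas come from earlier work. Decomposition groups are recovered in the manner of Neukirch and Pop, by means of a theorem of Koenigsmann \cite{koenigsmann}. Tamagawa \cite{tamagawa} discovered, for open subsets of the projective line, that the $p$-ranks of Kummer coverings encode additive relations, and Lemma \ref{key} is a local counterpart of this in dimension two. The use of projective geometry to rebuild a field goes back to Bogomolov's program (cf.\ \cite{bt}).

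\section*{Notation}
A field $K$ is called {\it admissible of type $(m,d)$} if it is given as a finitely generated extension of transcendence degree $d$ of $\Frac(A)$, with $A$ as in the introduction and of dimension $m\ge0$. We call $n:=m+d$ the dimension of $K$. We write $\m$ for the maximal ideal of $A$, $k\subset A$ for its coefficient field, and $\m^+$ for the maximal ideal of $A^+$. If $d=0$, we usually replace $A$ by its normalization in $K$. Note that $A$ is compact. We fix an odd prime $\ell\ne p$.

We put $\wp:=F-1$ and write $[a]$ for the class of $a$ in $H^1(K,\bF_p)=K/\wp K$. For a valuation $w$ of $\ol K$, the groups $D_w\supset I_w\supset P_w$ are its decomposition, inertia and wild inertia groups in $G_K$, and $\kappa(w)$ is the residue field of $w|_K$. We use similar notation for primes of $A^+$. A cohomology class is {\it split} (resp.\ {\it unramified}) at $w$ if it vanishes on $D_w$ (resp.\ $I_w$).

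When an isomorphism $\Phi:G_{K_1}\to G_{K_2}$ is given, $x'$ denotes the object over $K_2$ which corresponds to an object $x$ over $K_1$. Everything we prove about $\Phi$ applies as well to corresponding finite extensions of $K_1$ and $K_2$.

\begin{rem}\label{facts}
We will use the following known results, where $K$ is admissible of dimension $n$.
\begin{enumerate}
\item We have $\cd_p(K)\le1$, and $\cd_\lambda(K)=n+1$ for every prime $\lambda\ne p$ (Gabber, see \cite{sato}, Theorem 4.1, together with \cite{serre}, II.4.2).
\item If an $\ell$-Sylow subgroup of the absolute Galois group of a field is not procyclic and has a non-trivial abelian closed normal subgroup, then the field has a non-trivial henselian valuation (\cite{koenigsmann}; \cite{ep}, \S5.4). Distinct valuations $v,w$ of $\ol K$ of rank one satisfy $D_v\cap D_w=1$ (F.~K.~Schmidt; \cite{ep}, Theorem 4.4.1).
\item If $K$ is neither finite nor local, then it is Hilbertian, and hence $G_K$ has no non-trivial prosolvable closed normal subgroup (\cite{fj}, \S\S13.4, 15.4, 16.11).
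\item Every isomorphism between absolute Galois groups of global function fields is induced by a unique isomorphism of their separable closures \cite{uchida2}.
\end{enumerate}
In the remaining items $K$ is of type $(2,0)$.
\begin{enumerate}
\item[(5)] The divisor class group of $A$ is finite. Indeed, on a resolution $Y$ \cite{lipman} the intersection matrix is non-degenerate, and the numerically trivial line bundles form a finite group because $k$ and $H^1(Y,\cO_Y)$ are finite.
\item[(6)] For $N$ prime to $p$, the sum of the local invariants identifies the cokernel of $H^3(K,\mu_N^{\otimes2})\to\bigoplus_{\p}H^3(D_{\p},\mu_N^{\otimes 2})$ with $\bZ/N$, where $\p$ runs through the primes of $A$ of height one (\cite{saito}, \S5).
\item[(7)] Fix an extension to $\ol K$ of a discrete valuation of $K$ centered at $\m$. If the image in $H^2_{\m}(A^+)$ of a class $[c/ab]\in H^2_{\m}(A)$ is killed by elements of $A^+$ of arbitrarily small value, then this image is zero. Indeed, $c$ lies in the tight closure of $(a,b)$ by \cite{hh}, Theorem 3.1, hence in $(a,b)A^+$ by \cite{smith}. Note that every system of parameters is a regular sequence on $A^+$, which is a union of Cohen--Macaulay rings.
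\end{enumerate}
\end{rem}

\section{Preliminary on valuations and local cohomology}\label{sec2}
Let $K$ be admissible of dimension $n$, and let $w$ be a valuation of $\ol K$ of rank one which is non-negative on $A$. Let $r_w$ be its rational rank and $\q$ its center on $A$. Put $m_w:=\dim(A/\q)$, and let $d_w$ be the transcendence degree of $\kappa(w)$ over $\kappa(\q)$. By Remark \ref{facts} (1) and Abhyankar's inequality \cite{abhyankar},
\[ \cd_\ell(D_w)\le r_w+m_w+d_w+1\le n+1. \]
If the second inequality is an equality, then by loc.\ cit.\ the value group of $K$ is $\bZ^{r_w}$ and $\kappa(w)$ is admissible of type $(m_w,d_w)$, so that the first is an equality too. We write $\cV(K)$ for the set of these $w$.

\begin{lem}\label{dec}
Let $K_1$ and $K_2$ be admissible fields, the first of dimension $n\ge2$, and let $\Phi:G_{K_1}\to G_{K_2}$ be an isomorphism. Then the two fields have the same characteristic and dimension, and there is a unique bijection $w\mapsto w'$ from $\cV(K_1)$ to $\cV(K_2)$ with $\Phi(D_w)=D_{w'}$. If $\kappa(w)$ is Hilbertian, then so is $\kappa(w')$, and we have $\Phi(I_w)=I_{w'}$ and $r_w=r_{w'}$.
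\end{lem}
\begin{proof}
The first assertion follows from Remark \ref{facts} (1). Let $w\in\cV(K_1)$. An $\ell$-Sylow subgroup of $D_w$ has cohomological dimension $n+1$ and meets $I_w$ in a non-trivial abelian normal subgroup. By Remark \ref{facts} (2), we have $\Phi(D_w)\subset D_v$ for a non-trivial valuation $v$ of $\ol K_2$.

We claim that $\cO_v[A_2]\ne\ol K_2$. Otherwise $v$ is unbounded below on $\m_2$. Given a non-zero $b\in A_2^+$, take $a\in\m_2$ with $v(a)<0$ and $v(ab)<0$, and write
\[ b=\frac{1+ab}{1+a}\cdot\frac{1+a^{-1}}{1+(ab)^{-1}}. \]
Let $L$ be the henselization of $\Frac(A_2)$ at $v$. By Hensel's lemma for $A_2[b]$ and for $v$, the element $b$ is an $\ell$-th power in $L(b)$. Thus every algebraic extension of $L$ has an $\ell$-divisible multiplicative group. Hence $\cd_\ell(L)=0$ and $\cd_\ell(D_v)\le n$, a contradiction.

The valuation ring $\cO_v[A_2]$ has finite rank by Abhyankar's inequality. Its coarsening $w'$ of rank one satisfies $\Phi(D_w)\subset D_{w'}$, so $w'\in\cV(K_2)$. The same argument for $\Phi^{-1}$ and Schmidt's theorem give the bijection. Finally, $D_w$ is prosolvable if $\kappa(w)$ is finite or local. Otherwise $I_w$ is the largest prosolvable closed normal subgroup of $D_w$ by Remark \ref{facts} (3), and $r_w=\cd_\ell(I_w)$.
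\end{proof}

The next lemma gives the uniqueness in Theorem \ref{main}.

\begin{lem}\label{unique}
Let $K$ be of type $(n,0)$ with $n\ge1$. An automorphism $\alpha$ of $\ol K$ which commutes with an open subgroup of $G_K$ is an integral power of $F$.
\end{lem}
\begin{proof}
We may assume that $\alpha$ commutes with $G_K$. Then it preserves $K^{\perf}$, and by Schmidt's theorem it preserves every valuation ring in $\cV(K)$.

Assume $K=k((t))$. Since $\alpha$ is continuous, $\alpha(K)=k((\alpha t))$ lies in some $K^{1/p^e}$, which is finite and purely inseparable over it. After multiplying $\alpha$ by a power of $F$, we may therefore assume $\alpha(K)=K$. Now $\alpha$ acts trivially on $K/\wp K=\Hom(G_K,\bF_p)$. The pairing $\mathrm{Tr}_{k/\bF_p}\mathrm{Res}(a\,dg/g)$ is $\alpha$-invariant and depends only on $[a]$ and $g$. Hence $d\log(\alpha g)=d\log g$ for all $g\in K^\times$. Applying this to $g$ and $1+g$, we get $\alpha g=g$ whenever $dg\ne0$. So $\alpha$ is the identity on $K$. The same argument applies to every finite separable extension of $K$, whence $\alpha=1$.

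If $n\ge2$, then $\alpha$ preserves $A^+$ and each of its primes $\p$ of height one. By induction it acts on $A^+/\p$ as a power of $F$. The exponent is determined by the action on $\ol k$, so it does not depend on $\p$. The intersection of all $\p$ is zero, and the assertion follows.
\end{proof}

Let $R$ be a two-dimensional noetherian normal local domain on which $F$ is finite, with maximal ideal $\m$ and punctured spectrum $U$. For a reduced effective divisor $Z$ on $U$, possibly zero, consider the artinian module
\[ \cH(Z):=H^1(U,\cO_U(-Z)), \]
and let $s(\eta)$ denote the least $s\ge0$ such that $\m^s$ kills $\eta\in\cH(Z)$. If the divisor $\dv(g)+(p^r-1)Z$ is effective, then $y\mapsto gy^{p^r}$ induces an additive endomorphism $gF^r$ of $\cO_U(-Z)$ and of $\cH(Z)$.

\begin{lem}\label{size}
\begin{enumerate}
\item Assume that all coefficients of $\dv(g)+(p^r-1)Z$ lie in $[0,p^r)$. Then there is a constant $c$ with $s(\eta)\le p^{-r}s(gF^r\eta)+c$ for all $\eta\in\cH(Z)$.
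\item If $R$ is henselian with finite or separably closed residue field, then $H^1(U,\bF_p)$ is finite.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The assumption says that the $\cO_U$-linear injection $\cO_U(-Z)\to F^r_*\cO_U(-Z)$ given by $gF^r$ has a locally free cokernel $Q$. The module $H^0(U,Q)$ is finitely generated, so the kernel of $gF^r$ on $\cH(Z)$ is killed by a power of $\m$. If $p^rs\ge s(gF^r\eta)$, then $\m^s\eta$ lies in this kernel. This gives the inequality.

(2) By the Artin--Schreier sequence, it suffices to show that $F$ has finitely many fixed points on $\cH(0)$. By (1), they generate a submodule $M$ of finite length. Since $F$ is nilpotent on $\m M$, they inject into the finite-dimensional space $M/\m M$, on which $F$ has finitely many fixed points.
\end{proof}

\begin{lem}\label{bertini}
Let $K$ be of type $(n,0)$.
\begin{enumerate}
\item If $n\ge3$, there is a non-zero $f_0\in\m$ such that $\Spec(A/f_0)$ is irreducible and $A$ is regular at every prime of height two containing $f_0$. Moreover, $G_K$ is topologically generated by the groups $D_{\p}$ with $\p\subset A^+$ of height one.
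\item If $n\ge2$, only finitely many classes in $H^1(K,\bF_p)$ are unramified at all primes of height one.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By the local Bertini theorem (\cite{flenner}, \cite{trivedi}), there is an $f_0\in\m$ which avoids the finitely many singular primes of height two and lies in $\q^{(2)}$ for no prime $\q\ne\m$. Let $\tilde A$ be the normalization of $A$ in a finite extension which is unramified in codimension one. By the purity of the branch locus, $\tilde A$ is \'etale over $A$ at the primes of height two containing $f_0$. So $\Spec(\tilde A/f_0)$ is regular in codimension one. It is also connected in codimension one (\cite{sga2}, XIII.2.1), hence irreducible. Thus, for a prime $\p_0\ni f_0$ of height one, $D_{\p_0}$ maps onto the quotient of $G_K$ by all inertia groups $I_{\p}$. This proves (1).

(2) For $n\ge3$, the preceding argument embeds the group in question into the analogous group for $\kappa(\p_0)$. So we are reduced to $n=2$, which is Lemma \ref{size} (2).
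\end{proof}

\section{Inertia groups and Kummer maps}\label{sec3}
Let $\Phi:G_{K_1}\to G_{K_2}$ be as in Lemma \ref{dec}. Let $\cP(K)$ be the set of $w\in\cV(K)$ with $r_w=1$ and $d_w=0$. If $K$ is of type $(n,0)$, this is the set of primes of $A^+$ of height one. If $n=2$, we call the members of $\cP(K)$ {\it curves}. The other members of $\cV(K)$ are then {\it vertical} (with $\kappa(w)$ a global field) or {\it irrational} (with $r_w=2$ and $\kappa(w)$ finite).

\begin{lem}\label{inertia2}
If $n=2$, then $w\mapsto w'$ preserves these three kinds of valuations, and $\Phi(I_C)=I_{C'}$ for every curve $C$.
\end{lem}
\begin{proof}
Vertical valuations are preserved by Lemma \ref{dec}. The group $H^1(D_w,\bF_p)$ is uncountable for a curve. It is countable for an irrational $w$, because $K$ then has a countable $w$-dense subset. This proves the first assertion. We prove the second in five steps.

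\step0 The group $G_{\kappa(C)}$ is torsion-free, so we may pass to open subgroups and assume $\mu_\ell\subset K_1,K_2$. It has no non-trivial abelian closed normal subgroup, since its wild inertia group is a free pro-$p$ group of infinite rank, on whose abelianization the tame quotient acts faithfully. Thus $I_C/P_C$ is the largest abelian closed normal subgroup of $D_C/P_C$. By symmetry it suffices to show $P_{C'}\subset\Phi(P_C)$.

Suppose that this fails. In some finite quotient of $G_{K_2}$, the image of $P_{C'}\Phi(P_C)$ is then a $p$-group with a character of order $p$ which is trivial on $\Phi(P_C)$ but not on $P_{C'}$. Replace $K_1$ and $K_2$ by the fields fixed by the kernel of this character, keeping the rings $A_i$, and from now on restrict all valuations to these fields. Each $K_i$ now has an $A_i$-automorphism $\gamma$ of order $p$. These commute with the isomorphism $\chi\mapsto\chi'$ from $H^1(K_1,\bF_p)$ to $H^1(K_2,\bF_p)$ and fix $C$ and $C'$, and
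\begin{equation}\label{absurd}
\gamma\text{ acts non-trivially on }\kappa(C)\text{ and trivially on }\kappa(C').
\end{equation}

\step1 We make the following choices for both fields, omitting indices and primes. Take $a\in\m$ which is a unit at $C$. The curves other than $C$ are the closed points of an affine Dedekind scheme (use Remark \ref{facts} (5) for the type $(2,0)$). So there is a $\zeta\in K$ whose only pole among the curves is $C$. For $K_1$ we arrange that $\gamma\zeta-\zeta$ has a pole of the same order as $\zeta$. To do so, take a unit $g$ at $C$ whose residue is not $\gamma$-invariant, and multiply it by a suitable $\gamma$-invariant function.

By resolution of singularities \cite{lipman}, there is a regular projective model $Y$ of $K$ over $A$ with an action of $\gamma$ and with the following properties. Its closed fiber is a divisor. At the point $y$ where the closure of $C$ meets this fiber, there are regular parameters $t$ and $u$ defining the reduced fiber and $C$, respectively. The functions $a$ and $\zeta$, and $\gamma\zeta-\zeta$ in the case of $K_1$, are monomials in $t,u$ up to units of $\cO_{Y,y}$. Write $\wh\cO_{Y,y}=k_y[[t,u]]$.

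For an irrational number $\rho>0$, let $w_\rho$ be the monomial valuation with $w_\rho(t)=1$ and $w_\rho(u)=\rho$. Below, $\rho$ is always irrational. The restriction of $\chi\in H^1(K,\bF_p)$ to $D_{w_\rho}$ has a unique representative
\[ \chi_\rho=\sum_{i+\rho j\le0}c_{ij}t^iu^j\in k_y[t^{\pm1},u^{\pm1}] \]
in which $c_{00}$ lies in a fixed additive complement of $\wp k_y$, and $c_{ij}=0$ for all other $(i,j)\in p\bZ^2$. For an integer $J>0$, we call $\chi$ {\it $J$-regular} if the following hold for $\rho>J$: the polynomial $\chi_\rho$ involves only exponents $j\ge-J$, and each $c_{ij}$ is independent of $\rho$ as long as $i+\rho j\le0$. The $J$-regular classes form a subgroup.

Every element of $K$ lies in $k_y[[t,u/t^J]][1/tu]$ for some $J$. It thus has a single expansion which is valid in $k_y((t))((u))$ and at every $w_\rho$ with $\rho>J$. Therefore every class is $J$-regular for some $J$, and a class which is not split at $C$ is not split at $w_\rho$ for large $\rho$.

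\step2 We claim that for large $\rho$ the valuation $w_\rho$ of $K_1$ corresponds to a monomial valuation $w_{\psi(\rho)}$ of $K_2$, and that $\psi(\rho)\to\infty$. The proof applies equally with the two fields exchanged.

If $w$ is a curve or is irrational, then the quotient of $H^1(D_w,\bF_\ell)$ by the image of $\Hom(D_w,\bZ_\ell)$ is $\Gamma/\ell\Gamma$. Here $\Gamma\simeq\bZ^2$ is the value group of $w$ or, for a curve, of its refinement of rank two. The Kummer classes of $t,u\in K_2$ form a basis of this quotient at $C'$. So the corresponding classes of $K_1$ form a basis at $C$. They also form a basis at $w_\rho$ for large $\rho$, since a given function has the same leading monomial at both. Hence the irrational valuation $w:=(w_\rho)'$ takes rationally independent values on $t,u\in K_2$.

Now fix a large $N$. The function $a^N\zeta\in K_2$ is regular and vanishes at every closed point of $Y$ other than $y$. At $y$ it is $t^iu^{-j}$ times a unit, where $j>0$ is fixed and $i\to\infty$ with $N$. Its class is not split at $C'$, because no other monomial in its expansion has exponents proportional to $(i,-j)$. By Step 1 applied to $K_1$, this class is not split at $w$ for large $\rho$, so $w(a^N\zeta)\le0$. Thus $w$ is centered at $y$ and $w(u)/w(t)\ge i/j$. Since $w(t)$ and $w(u)$ are rationally independent, $w$ is monomial. This proves the claim.

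\step3 Let $\chi$ be $J$-regular, not split at $C$, and split at $w_{\rho_0}$ for some $\rho_0>J$. A monomial $t^iu^j$ which occurs in some $\chi_\rho$ with $\rho>\rho_0$ then satisfies $-J\le j<0$ and $i/|j|>\rho_0$. We define the {\it depth} $\dep(\chi)\in\frac1{J!}\bZ$ as the least of these ratios $i/|j|$. For $\rho>\rho_0$, the class $\chi$ is split at $w_\rho$ if and only if $\rho<\dep(\chi)$.

Consider the classes
\[ \alpha_N:=[a^N\zeta],\quad \beta_N:=[a^N(\gamma\zeta-\zeta)]\quad\text{over }K_1,\qquad \lambda'_N:=[a^N\zeta]\quad\text{over }K_2, \]
and the corresponding classes $\alpha'_N$, $\beta'_N$, $\lambda_N$. We claim that there is one $J$ such that all six are $J$-regular for all large $N$. Indeed, the restriction of $[g\zeta]'$ to any irrational valuation of $K_2$ is a locally constant function of $g\in A_1$. So the elements $g$ for which $[g\zeta]'$ is $J$-regular form a closed subgroup of $A_1$. These subgroups exhaust $A_1$, and by Baire's theorem one of them is open. This proves the claim for $\alpha'_N$, and the same argument applies to the other sequences.

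Fix $\rho_0>J$. At any given irrational valuation, each of the six classes is split for large $N$. So their depths are defined for large $N$ and tend to infinity. By Step 2, strict inequalities between large depths are preserved in passing from one field to the other. From the monomial forms at $y$, we see that $\dep(\beta_N)-\dep(\alpha_N)$ is constant and that the numbers $\dep(\lambda'_N)$ form an increasing arithmetic progression.

\step4 On $K_2$, the automorphism $\gamma$ has order $p$ and is trivial modulo $u$ by \eqref{absurd}. Hence $\gamma t/t$ and $\gamma u/u$ lie in $1+uk_y[[t,u]]$, and
\[ w_\rho(\gamma h-h)\ge w_\rho(h)+\rho \]
for every Laurent polynomial $h$. Put $\delta:=\dep(\alpha'_N)$, let $\delta<\rho<\delta+\delta/J$, and take $h=(\alpha'_N)_\rho$. Then $w_\rho(h)\ge-J(\rho-\delta)>-\rho$, so $\beta'_N=\gamma\alpha'_N-\alpha'_N$ is split at $w_\rho$. Consequently $\dep(\beta'_N)-\dep(\alpha'_N)\to\infty$.

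The number of $M$ with $\dep(\alpha'_N)<\dep(\lambda'_M)<\dep(\beta'_N)$ is therefore unbounded as $N\to\infty$. But the corresponding numbers $\dep(\lambda_M)$ are distinct elements of $\frac1{J!}\bZ$ between $\dep(\alpha_N)$ and $\dep(\beta_N)$, an interval of constant length. This contradiction completes the proof.
\end{proof}

\begin{prop}\label{inertia}
For any $n\ge2$, the map $w\mapsto w'$ sends $\cP(K_1)$ onto $\cP(K_2)$, and $\Phi(I_w)=I_{w'}$ for $w\in\cP(K_1)$. If one of the two fields is of type $(n,0)$, then so is the other.
\end{prop}
\begin{proof}
We use induction on $n$. For $n=2$ the first assertion is Lemma \ref{inertia2}. For $n\ge3$ it follows from Lemma \ref{dec} and from the second assertion for the residue fields of the valuations with $r_w=1$.

For the second assertion, let $K$ be of type $(m,d)$, and consider the group of classes in $H^1(K,\bF_p)$ which are unramified on $\cP(K)$. It is finite if $d=0$, by Lemma \ref{bertini} (2). It is infinite if $d\ge2$, since $\cP(K)$ is empty. It is also infinite if $d=1$, since it then contains the image of $H^1(\Frac(A),\bF_p)$.
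\end{proof}

\begin{prop}\label{kummer}
Let $K_1$ and $K_2$ be of type $(2,0)$. There is a $\Phi$-equivariant isomorphism
\[ \phi:\ol K_1^\times/(1+\m_1^+)\lra\ol K_2^\times/(1+\m_2^+) \]
with the following properties.
\begin{enumerate}
\item An element $g$ has a zero $($resp.\ a pole$)$ at a curve $C$ if and only if $\phi(g)$ has a zero $($resp.\ a pole$)$ at $C'$.
\item For corresponding finite extensions $L_i/K_i$, the map $\phi$ sends the classes of elements of $L_1^{\perf}$ onto those of $L_2^{\perf}$. For $g\in L_1^{\perf}$ and a representative $\phi(g)\in L_2^{\perf}$, the modules $M_q(g)$ and $M_q(\phi(g))$ over $G_{L_1}\simeq G_{L_2}$ are isomorphic.
\end{enumerate}
\end{prop}
\begin{proof}
Let $N$ be prime to $p$, and take corresponding finite Galois extensions of $K_1$ and $K_2$ which contain $\mu_N$. By Remark \ref{facts} (6), the cokernel considered there, formed for these extensions with coefficients in $\bZ/N$, is the Galois module $\mu_N^{\otimes-2}$. So $\Phi$ respects the squares of the cyclotomic characters. These characters take values in the torsion-free group $\Aut(\ol\bF_p)$, so $\Phi$ respects the characters themselves.

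Fix a vertical $E\in\cV(K_1)$. By Lemma \ref{dec} and Remark \ref{facts} (4), $\Phi$ induces an isomorphism $\sigma_E$ between the separable closures of $\kappa(E)$ and $\kappa(E')$. Its restriction $\tau:\ol k_1\to\ol k_2$ is $\Phi$-equivariant by what we have just shown. Put $\Lambda:=\varprojlim\bZ/N$ and $\wh{K^\times}:=\varprojlim K^\times/N=H^1(K,\Lambda(1))$, with $N$ prime to $p$. Then $\Phi$ and $\tau$ give an isomorphism $\wh\phi:\wh{K_1^\times}\to\wh{K_2^\times}$.

For a curve or a vertical valuation $w$, restriction to $I_w$ gives the normalized valuation $v_w:\wh{K^\times}\to\Lambda$. Since $\Phi(I_w)=I_{w'}$, we have $v_{w'}\circ\wh\phi=u_wv_w$ with $u_w\in\Lambda^\times$. By Remark \ref{facts} (5), an element of $\wh{K^\times}$ with divisor zero is torsion, and the elements whose divisor is a finite sum with coefficients in $\bZ[1/p]$ form the group $(K^{\perf})^\times$ modulo principal units. Moreover, each curve $C$ is the zero set of some $f_C\in\m$.

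Comparing divisors, we find positive integers $i,j$ with $\wh\phi(f_C)^i=f_{C'}^{\,ju_C}$. Applying $v_{E'}$, we see that the unit $u_C/u_E$ of $\Lambda$ is a positive rational number, hence a power of $p$. Thus $\phi_0:=u_E^{-1}\wh\phi$ maps the classes of elements of $K_1^{\perf}$ onto those of $K_2^{\perf}$, and it preserves zeros and poles.

We show that $u_E$ is a power of $p$. Fix a non-zero $f_0\in\m_1$. For a non-zero $f\in\m_1$ put $g:=f^{v_E(f_0)}/f_0^{v_E(f)}$, and denote residues at $E$ and $E'$ by bars. Restricting Kummer classes to $D_E$, we get
\[ \dv(\sigma_E(\ol g))=u_E\cdot\dv\big(\ol{\phi_0(g)}\big). \]
On a regular model on which $E$ is a divisor, the poles of $\ol g$ lie in the finite set where $E$ meets the other components of $\dv(f_0)$. Every other closed point of $E$ is a zero of $\ol g$ if we take $f=f_C$ for a curve $C$ through that point. Likewise the poles of $\ol{\phi_0(g)}$ lie in a finite set independent of $f$. Hence $u_E$ is rational and positive, as required.

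So $\wh\phi$ itself has the properties of $\phi_0$. Applying this to all finite extensions, with the same $E$ and $\tau$, we obtain $\phi$. Finally, $M_q(g)$ is the module $\bF_q\subset\ol k$ twisted by the Kummer cocycle of $g^{-1}$ with values in $\bF_q^\times$. The last assertion follows because $\tau$ is additive.
\end{proof}

\section{Key results on unramified cohomology}\label{sec4}
Let $A$ be of dimension two, with punctured spectrum $U$. Recall that $\Sigma_q(g)$ is the group of classes in $H^1(K,M_q(g))$ which are unramified at all curves. The map $F$ gives $\Sigma_q(g)\simeq\Sigma_q(g^p)$.

Fix a reduced effective divisor $Z$ on $U$ with at least two points. Take $f\in\m$ with zero set $Z$, and put $B:=A[1/f]$. Put $\cH:=\cH(0)=H^2_{\m}(A)$, and write $\eta\mapsto\ol\eta$ for the natural map $\cH(Z)\to\cH$. Multiplication by $f$ on $\cH(Z)$ factors through this map. Put
\[ \cN:=\ker\big(\cH\to H^2_{\m}(A^+)\big),\qquad V:=\{v\in\cH(Z)\mid F^rv=v\text{ for some }r>0\}. \]
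Then $V$ is a $k$-vector space. For $g\in B$ and $v\in V$ we define
\[ g\cdot v:=(gF^r)(v)\in\cH(Z), \]
where $r$ is large and $F^rv=v$. This does not depend on $r$. It is $A$-linear in $g$ and $k$-linear in $v$, and we have $1\cdot v=v$ and $F(g\cdot v)=g^p\cdot Fv$. We call $g$ {\it negligible} if $\ol{g\cdot v}\in\cN$ for all $v\in V$.

\begin{lem}\label{key}
\begin{enumerate}
\item The space $V$ is finite and non-zero, and the map $B\to\Hom_k(V,\cH)$ sending $g$ to $(v\mapsto\ol{g\cdot v})$ is surjective.
\item Let $g\in B$ have polar set $Z$. Then $g$ is not negligible if and only if there is an $h\in A^{\perf}$ vanishing on $Z$ such that $hg$ has polar set $Z$ and $\Sigma_q(hg)\ne0$ for infinitely many $q$.
\end{enumerate}
\end{lem}

\noindent
Before proving the lemma we derive two consequences for the map $\phi$ of Proposition \ref{kummer}. We write $\phi(g)$ for any representative of the class in question.

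\begin{cor}\label{member}
For non-zero $a,b,c\in A_1^+$, we have $c\in(a,b)A_1^+$ if and only if $\phi(c)\in(\phi(a),\phi(b))A_2^+$.
\end{cor}
\begin{proof}
The map $\phi$ preserves divisibility. By Remark \ref{facts} (5), any two non-zero elements of $A_1^+$ have a greatest common divisor. Dividing by it, we are reduced to the case that $a,b$ is a system of parameters, and then so is $\phi(a),\phi(b)$. Enlarging $K_1$, we may assume $a,b,c\in A_1$. By symmetry it suffices to assume $c\notin(a,b)A_1^+$ and to show $\phi(c)\notin(\phi(a),\phi(b))A_2^+$.

The class $\eta:=[1/ab]\in\cH$ satisfies $a\eta=b\eta=0$ and $c\eta\notin\cN$. Choose $Z$ disjoint from the zeros of $abc$. By Lemma \ref{key} (1), there is a $g\in B$ with $\ol{g\cdot V}=k\eta$. We may assume that $g$ has polar set $Z$, by adding $h/f^N$ with $N$ large and $h$ an element of a high power of $\m_1$ which is prime to $f$. Then $ag$, $bg$ and $cg$ have polar set $Z$. The first two are negligible and the third is not.

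Replace $K_2$ by $K_2^{1/p^e}$ so that it contains $\phi(a),\phi(b),\phi(c),\phi(g)$. The criterion of Lemma \ref{key} (2) is preserved by $\phi$, by Propositions \ref{inertia} and \ref{kummer}. So, with respect to $Z'$, the elements $\phi(a)\phi(g)$ and $\phi(b)\phi(g)$ are negligible and $\phi(c)\phi(g)$ is not. Hence some element of $H^2_{\m_2}(A_2^+)$ is killed by $\phi(a)$ and $\phi(b)$ but not by $\phi(c)$. This proves the assertion.
\end{proof}

\begin{cor}\label{lattice}
The map $\phi$ induces an isomorphism from the lattice of ideals of $A_1^+$ to that of $A_2^+$. It sends $cA_1^+$ to $\phi(c)A_2^+$ and preserves products.
\end{cor}
\begin{proof}
For an ideal $\fa$, let $\phi(\fa)$ consist of zero and of all representatives of $\phi(c)$ for non-zero $c\in\fa$. It is an ideal by Corollary \ref{member}, and the same holds for $\phi^{-1}$. The resulting bijection preserves inclusions, hence sums. It preserves products of principal ideals, hence all products.
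\end{proof}

The remainder of this section is devoted to the lemma.

\begin{proof}[Proof of Lemma {\rm\ref{key}}]
\step0 We begin with three general observations. Since $H^2_{\m}(A^+)\ne0$, local duality gives a non-zero $A$-linear map from $A^+$ to the canonical module, which embeds into $A$. Hence there is an $A$-linear map
\begin{equation}\label{pi}
\pi:A^+\lra A\qquad\text{with}\qquad\delta:=\pi(1)\ne0.
\end{equation}
The module $\cN$ is stable under $F$ and killed by $\delta$. So it is killed by $\delta F^r$ for all $r$, and by Lemma \ref{size} (1) there is a $\nu$ with $f^\nu\cN=0$.

Next, for $\eta\in\cH$ and a fixed integer $M$,
\begin{equation}\label{small}
c_eF^e\eta=0\text{ with }c_e\in A-\m^M\text{ for infinitely many }e\quad\Longrightarrow\quad\eta\in\cN.
\end{equation}
Indeed, $c_e^{1/p^e}$ kills the image of $\eta$ in $H^2_{\m}(A^+)$. The valuation in Remark \ref{facts} (7) is bounded on the compact set $A-\m^M$, so that remark applies.

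Finally, the Matlis dual of $\cH(Z)$, or of $\cH$, is torsion-free of rank one. We identify it with an ideal $\omega\subset A$. For $c_i\in\omega$ we have
\begin{equation}\label{matlis}
\textstyle\sum_i\langle c_i,\eta_i\rangle=0\quad\Longrightarrow\quad\sum_ic_i\eta_i=0,
\end{equation}
because $\langle c,c_i\eta_i\rangle=c\langle c_i,\eta_i\rangle$ for all $c\in\omega$.

\step1 We prove (1). By Lemma \ref{size} (1) for the map $F$, the function $s$ is bounded on $V$, so $V$ is finite. A non-trivial idempotent of $H^0(Z,\cO_Z)$ does not come from the local ring $A$. Its boundary is therefore a non-zero element of $V$.

Let $(v_i)$ be a basis of $V$, and choose $q=p^r$ such that $F^r$ is the identity on $V$. Call a tuple $(c_i)$ in $A$ a relation if $\sum c_i\,\ol{g\cdot v_i}=0$ for all $g\in B$. If the map in (1) is not surjective, then a non-zero relation exists by Matlis duality and \eqref{matlis}. Take one with the fewest non-zero entries, say with $c_1\ne0$. The $q$-th powers generate the $A$-module $B$, so $(c_i^q)$ is also a relation. By minimality, $c_i^q=c_1^{q-1}c_i$, that is, $c_i/c_1\in k$.

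Thus there is a non-zero $v\in V$ with $c_1\ol{g\cdot v}=0$ for all $g\in B$. Applying this to the powers $g^{q^j}$ and using \eqref{small}, we get $\ol{g\cdot v}\in\cN$ for all $g$. Then $v=f^{\nu+1}(f^{-\nu-1}\cdot v)=0$, a contradiction.

\step2 Let $g\in B$ have polar set $Z$. We show that for large $q=p^r$,
\begin{equation}\label{sigma}
\Sigma_q(g)\simeq\{\eta\in\cH(Z)\mid gF^r\eta=\eta\}\subset g\cdot V.
\end{equation}
Let $\iota:\Spec(K)\to U$ be the inclusion. The endomorphism $1-gF^r$ of the \'etale sheaf $\cO_U(-Z)$ is surjective. If $q-1$ exceeds all $|v_C(g)|$, then $gy^q=y$ has a non-zero solution in the strict henselization of $K$ at $C$ only when $v_C(g)=0$, and the solution is then a unit. So the kernel of $1-gF^r$ is $\iota_*M_q(g)$, whose first cohomology group is $\Sigma_q(g)$. For $y\in H^0(U,\cO_U(-Z))$ we have $gy^{q-1}\in\m$, so $1-gF^r$ is bijective on this complete module. This gives the isomorphism in \eqref{sigma}.

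Since $g$ has a pole at each point of $Z$, Lemma \ref{size} (1) applies to $gF^{r_0}$ for some $r_0>0$. It also applies to $F$. Let $c$ be a constant which serves for both. Let $\eta$ be fixed by $gF^r$, and consider the cycle
\[ \eta\mapsto F\eta\mapsto\dotsb\mapsto F^{r-r_0}\eta\mapsto gF^{r_0}(F^{r-r_0}\eta)=\eta. \]
The maximum $s_0$ of $s$ on this cycle satisfies $s_0\le s_0/2+c$. So the cycle lies in a finite set which depends neither on $r$ nor on $\eta$. For large $r$ it follows that $F^{r-r_0}\eta\in V$, and hence $\eta\in g\cdot V$.

\step3 We prove (2). Let $g$ be negligible, and let $h\in A^{\perf}$ vanish on $Z$ and be such that $hg$ has polar set $Z$. For large $e$ we have $h^{p^e}\in f^{\nu+1}A$, whence
\[ (hg)^{p^e}\cdot V=h^{p^e}F^e(g\cdot V)=0. \]
By \eqref{sigma}, we get $\Sigma_q(hg)=0$ for all large $q$.

Conversely, assume $\ol{g\cdot v}\notin\cN$ for some $v\in V$. For large $j$, the element $g_1:=fg^{p^j}$ has polar set $Z$, and $\eta:=g_1\cdot F^jv=fF^j(g\cdot v)$ satisfies $\ol\eta\notin\cN$, by \eqref{small} and $f^\nu\cN=0$. We claim that $V\subset A\,F^e\eta$ for large $e$. If this fails for some $e$, then an element $c_e$ of the dual $\omega$ of $\cH(Z)$ is orthogonal to $F^e\eta$ but not to $V$. Since $V$ is finite, the Artin--Rees lemma gives $c_e\notin\m^M$ with $M$ independent of $e$. Also $c_eF^e\eta=0$ by \eqref{matlis}. By \eqref{small}, this happens for only finitely many $e$.

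So there are $e$ and $h_1\in A$ such that $h_1F^e\eta$ equals $v_1:=F^{e+j}v$. Adding an element of a high power of $\m$, we may assume that $h_1$ is prime to $f$. Then $g_2:=h_1g_1^{p^e}$ has polar set $Z$, and $g_2\cdot v_1=v_1\ne0$. By \eqref{sigma}, we have $\Sigma_q(g_2)\ne0$ for infinitely many $q$. The element $h:=(h_1f^{p^e})^{1/p^{e+j}}$ has the required properties, since $(hg)^{p^{e+j}}=g_2$.
\end{proof}

\section{Proof of Theorem \ref{main} in dimension two}\label{sec5}
In this section $A_1$ and $A_2$ have dimension two. Put $R_i:=A_i^+$, and let $\wh R_i$ be its $\m_i$-adic completion. For a system of parameters $x,y$ of $R_i$, the ring $\wh R_i$ is the limit of the rings $R_i/(x^N,y^N)$, and there are exact sequences
\[ 0\lra R_i/(x^{N-1},y^N)\overset{x}{\lra} R_i/(x^N,y^N)\lra R_i/(x,y^N)\lra0. \]
Hence $x,y$ is a regular sequence on $\wh R_i$, and multiplication by any non-zero element of $R_i$ is a closed embedding of $\wh R_i$ into itself.

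\begin{prop}\label{formal}
There is a unique isomorphism of topological rings $\sigma:\wh R_1\to\wh R_2$ such that $\sigma(c)\wh R_2=\phi(c)\wh R_2$ for all non-zero $c\in R_1$. It is $\Phi$-equivariant.
\end{prop}
\begin{proof}
We use the following theorem of Ojanguren and Sridharan \cite{os}. Let two free modules of rank three over commutative rings be given, and call their free direct summands of rank one points. A bijection between the sets of points which preserves the relation $P_1\subset P_2+P_3$ in both directions is induced by an isomorphism of the modules, semilinear with respect to an isomorphism of the rings.

Let $\fa=(a,b)\subset R_1$ be generated by a system of parameters, and put $\fa':=\phi(\fa)$. The module $\fa^2/\fa^3$ is free of rank three over the local ring $R_1/\fa$. Its points are the cyclic submodules not contained in $\m_1^+\fa^2/\fa^3$. So Corollary \ref{lattice} gives an isomorphism $\sigma_{\fa}:R_1/\fa\to R_2/\fa'$ and a semilinear isomorphism $\fa^2/\fa^3\to\fa'^2/\fa'^3$ which agrees with $\phi$ on points. For $e_1:=a^2$, $e_2:=b^2$ and $c\in R_1$, we have in $\fa^2/\fa^3$
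\[ R_1ce_1=R_1e_1\cap\big(R_1e_2+R_1(e_2+ce_1)\big). \]
It follows that $\sigma_{\fa}(c)$ and $\phi(c)$ generate the same ideal of $R_2/\fa'$. Thus $\sigma_{\fa}$ induces $\phi$ on all ideals containing $\fa$.

An automorphism $\alpha$ of $R_1/\fa^2$ which fixes every ideal is the identity modulo $\fa$. Indeed, it fixes the submodules of the free module $\fa/\fa^2$ generated by $a$, $b$ and $a+b$, so it multiplies $a$ and $b$ by the same unit. It also fixes the submodule generated by $a+cb$, so $\alpha(c)\equiv c$ modulo $\fa$.

Now put $\fa_N:=(a^N,b^N)$. For $M\ge2N$ we have $\fa_M\subset\fa_N^2$, so the reduction of $\sigma_{\fa_M}$ modulo $\fa_N$ is independent of $M$. In the limit we obtain $\sigma$. It has the required property because the ideals $c\wh R_1$ and $\phi(c)\wh R_2$ are closed. The preceding paragraph also proves that $\sigma$ is unique. Its equivariance follows from this and from the equivariance of $\phi$.
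\end{proof}

\begin{prop}\label{algebraic}
We have $\sigma(A_1)\subset A_2^{1/p^e}$ for some $e$.
\end{prop}

\noindent
This implies Theorem \ref{main} in dimension two. Indeed, applying it to all finite extensions and to $\sigma^{-1}$, we get a $\Phi$-equivariant isomorphism $A_1^+\to A_2^+$. It respects the rings of invariants $A_i^{\perf}$, and Lemma \ref{unique} gives the uniqueness.

\begin{proof}
For every non-zero $a\in\m_1$, the element $\sigma(a)$ is a unit of $\wh R_2$ times an element of $A_2^{\perf}$. By Baire's theorem there are an integer $e$, a non-empty open subset $W\subset\m_1-\{0\}$ and a dense subset $\cD\subset W$ such that
\[ \sigma(a)\in\wh R_2^\times\cdot S\quad\text{for }a\in\cD,\qquad\text{where }S:=A_2^{1/p^e}. \]
Take $\pi:R_2\to S$ and $\delta=\pi(1)$ as in \eqref{pi} for the ring $S$. Extend $\pi$ continuously to $\wh R_2$, and put
\[ \partial(\xi):=\delta\xi-\pi(\xi)\qquad(\xi\in\wh R_2). \]
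This map is continuous and $S$-linear, and its kernel is $S$. Indeed, it vanishes on $S$. If $\partial(\xi)=0$, then $\delta\xi\in S$, so $\delta^j\partial(\xi^j)=0$ and $\delta\xi^j\in S$ for all $j$. As $S$ is noetherian and normal, this gives $\xi\in S$. So we have to show $\partial(\sigma(\lambda))=0$ for $\lambda\in A_1$.

Fix $a\in\cD$ and write $\sigma(a)=ub$ with $u$ a unit and $b\in S$. Let $a_1$ run through a sequence in $\cD$ which converges to $a$ and whose terms are prime to $a$. The ideal $(a,a_1)$ is open, and $(1-\lambda)a+\lambda a_1$ converges to $a$. So we can choose a second sequence $a_2\in\cD$ converging to $a$, such that
\[ a_2\equiv\lambda_1a_1\pmod a\qquad\text{with }\lambda_1\in A_1\text{ converging to }\lambda. \]
Write $\sigma(a_i)=u_ib_i$ with $u_i$ a unit and $b_i\in S$, and put $\beta:=\sigma(\lambda_1)u_1/u_2$. Then $b_2\equiv\beta b_1$ modulo $b\wh R_2$. Applying $\partial$, we get $b_1\partial(\beta)\in b\wh R_2$. Since $b,b_1$ is a system of parameters,
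\begin{equation}\label{beta}
\partial(\beta)\in b\wh R_2.
\end{equation}

The ring $S$ is compact, so we may assume that the sequences $b_1$ and $b_2$ converge in $S$. We have $b_i-(u/u_i)b=u_i^{-1}\sigma(a_i-a)\to0$, and multiplication by $b$ is a closed embedding. Hence $u/u_i$ converges to a unit $\epsilon_i$ of $\wh R_2$ with $\epsilon_ib\in S$. Then $\partial(\epsilon_i)=0$, so $\epsilon_i\in S^\times$. Thus $\beta$ converges to $\sigma(\lambda)\epsilon_2/\epsilon_1$, and \eqref{beta} gives $\partial(\sigma(\lambda))\in b\wh R_2$.

The set $\cD$ contains infinitely many pairwise coprime elements $a$. So $\partial(\sigma(\lambda))$ is divisible by infinitely many pairwise coprime non-units $b$ of $S$, hence by all their finite products. These products tend to zero, and therefore $\partial(\sigma(\lambda))=0$.
\end{proof}

\section{Proof of Theorem \ref{main} in higher dimensions}\label{sec6}
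Let $n\ge3$, and assume the theorem in dimension $n-1$. In this section $\p$ and $\q$ denote primes of $A^+$ of height one and two, respectively. `Almost all $\p$' means all $\p$ outside finitely many $G_K$-orbits. By Proposition \ref{inertia} and the induction hypothesis, for each $\p\subset A_1^+$ there is an isomorphism
\[ \sigma_{\p}:A_1^+/\p\lra A_2^+/\p' \]
which is equivariant for $\Phi:D_{\p}\to D_{\p'}$. It is unique up to powers of $F$.

\begin{lem}\label{compat}
\begin{enumerate}
\item There is a bijection $\q\mapsto\q'$ such that $\p\subset\q$ if and only if $\p'\subset\q'$, and in this case $\sigma_{\p}(\q/\p)=\q'/\p'$.
\item If $A_2$ is regular at $\q'\cap A_2$, then the isomorphisms $A_1^+/\q\to A_2^+/\q'$ induced by the $\sigma_{\p}$ with $\p\subset\q$ differ by powers of $F$.
\item One can choose all $\sigma_{\p}$ so that they agree on $\ol k_1$. Then $\sigma_{\gamma\p}\circ\gamma=\Phi(\gamma)\circ\sigma_{\p}$ for all $\gamma\in G_{K_1}$.
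\end{enumerate}
\end{lem}
\begin{proof}
(1) We first work with either field. Let $\p_1\subset\q$, and let $w$ be the associated valuation of rank two, so that $I_w=D_{\p_1}\cap I_{\q}$. For any $\p$, let $X(\p)\subset H^1(K,\bF_p)$ be the group of classes which are unramified at all primes of $A$ of height one other than $\p\cap A$. We claim that $\p\cap A\subset\q$ if and only if $X(\p)$ has infinite image in $\Hom(I_w,\bF_p)$.

If $\p\cap A\not\subset\q$, then the image is finite by Lemma \ref{size} (2), applied to the strict henselization of $A$ at $\q$. Assume $\p\cap A\subset\q$. The complement of the curve $V(\p\cap A)$ in $\Spec(A_{\q\cap A})$ is affine by the Hartshorne--Lichtenbaum theorem. So there is a $\zeta\in K$ with $w(\zeta)<0$ whose only pole is $\p\cap A$. The classes $[\zeta^j]$ with $p\nmid j$ define abelian $p$-extensions of $\bF_p(\zeta)$ of unbounded degree which are totally ramified at infinity. Since $w(\zeta)$ is divisible by only a finite power of $p$ in $w(K^\times)\simeq\bZ^2$, these classes have infinite image. This proves the claim.

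Now let $\p_1\subset\q\subset A_1^+$, and define $\q'$ by $\q'/\p'_1=\sigma_{\p_1}(\q/\p_1)$. Then $\Phi$ maps $D_{\p_1}\cap I_{\q}$ onto $D_{\p'_1}\cap I_{\q'}$. By the claim, applied to all finite extensions, we have $\p\subset\q$ if and only if $\p'\subset\q'$. Since $\q'$ is the union of the primes $\p'$ it contains, it does not depend on $\p_1$.

(2) Let $s_1,s_2:A_1^+/\q\to A_2^+/\q'$ be induced by $\p_1,\p_2\subset\q$. By the purity of the branch locus, $I_{\q'}$ is topologically generated by the groups $I_{\p'}$ with $\p'\subset\q'$. So $\Phi^{-1}(I_{\q'})\subset I_{\q}$ by (1). Both groups $D_{\p'_i}\cap D_{\q'}$ have open image in $D_{\q'}/I_{\q'}$, and it follows that $s_1^{-1}\gamma s_1=s_2^{-1}\gamma s_2$ for $\gamma$ in the intersection of these images. Lemma \ref{unique} now gives the assertion.

(3) The cyclotomic characters correspond on every $D_{\p}$, hence everywhere by Lemma \ref{bertini} (1). So every isomorphism $\ol k_1\to\ol k_2$ is $\Phi$-equivariant. Take $f_0\in A_2$ as in that lemma and a prime $\p'_0\ni f_0$, and let $\tau$ be the restriction of $\sigma_{\p_0}$ to $\ol k_1$. For a conjugate $\gamma\p_0$, the choice $\Phi(\gamma)\sigma_{\p_0}\gamma^{-1}$ also restricts to $\tau$. Any other $\p'$ lies in some $\q'\ni f_0$. This $\q'$ contains a conjugate of $\p'_0$, and $A_2$ is regular at $\q'\cap A_2$. By (2), we can choose $\sigma_{\p}$ so that it restricts to $\tau$. This condition determines $\sigma_{\p}$, which implies the last formula.
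\end{proof}

It remains to glue the maps $\sigma_{\p}$. We use the following lemma of Hartogs type.

\begin{lem}\label{glue}
Let $A$ be of dimension $n\ge3$, and let $\delta\in A$ be non-zero. Suppose that elements $\xi_{\p}\in A^+/\p$ are given for all $\p\not\ni\delta$. Assume that $\xi_{\gamma\p}=\gamma\xi_{\p}$ for $\gamma\in G_K$, and that $\xi_{\p_1}\equiv\xi_{\p_2}$ modulo every $\q\not\ni\delta$ which contains $\p_1$ and $\p_2$. Then there is a unique $\xi\in K^{\perf}$ which reduces to $\xi_{\p}$ for almost all $\p$.
\end{lem}
\begin{proof}
The uniqueness is clear. Assume first $A=S[[z]]$ with $S=k[[x_1,\dotsc,x_{n-1}]]$. For $\mu$ in the maximal ideal of $S$ with $\delta(\mu)\ne0$, the family gives an element $\xi_\mu\in S^{\perf}$ on the hypersurface $z=\mu$. By Baire's theorem, after raising the family to a $p$-power, we have $\xi_\mu\in S$ for all $\mu$ in a dense subset $\cD$ of a non-empty open set $W$ of such $\mu$.

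We choose $\mu_0,\mu_1,\dotsc$ in $\cD$ such that for each $j$,
\begin{equation}\label{general}
\prod_{i<j}(\mu_j-\mu_i)\text{ is square-free, and }\mu_j-\mu_i\text{ is prime to }\delta(\mu_i)\text{ for }i<j.
\end{equation}
Since $S$ is compact, these conditions are open in $\mu_j$. By induction they hold for $\mu_{j-1}+x_1^N+x_2^{N+1}\in W$ with $N$ large, because the elements $x_1^N+x_2^{N+1}$ are pairwise non-associated primes. So such a choice is possible.

We construct polynomials $\Xi_j\in S[z]$ with $\Xi_j(\mu_i)=\xi_{\mu_i}$ for $i\le j$, starting from $\Xi_0:=\xi_{\mu_0}$. By the assumed congruences, $\xi_{\mu_j}-\Xi_{j-1}(\mu_j)$ is divisible by every prime factor of every $\mu_j-\mu_i$ with $i<j$. By \eqref{general}, it equals $c_j\prod_{i<j}(\mu_j-\mu_i)$ for some $c_j\in S$. We put $\Xi_j:=\Xi_{j-1}+c_j\prod_{i<j}(z-\mu_i)$. These polynomials converge to an element $\xi\in A$.

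Let $\p\not\ni\delta$. Then $\xi_{\p}-\xi$ vanishes modulo every $\q\not\ni\delta$ which contains $\p$ and some $z-\mu_i$. By \eqref{general}, no $\q$ contains three of the elements $z-\mu_i$. So these $\q$ lie over infinitely many primes of $A$, and $\xi$ reduces to $\xi_{\p}$.

In general, $A$ is finite over a power series ring $A_0$ with fraction field $K_0$. Replacing $K$ by the separable closure of $K_0$ in $K$, we may assume that $K/K_0$ is separable. Let $(e_i)$ be a basis of $K/K_0$ contained in $A$, and let $(e_i^*)$ be the dual basis for the trace form. For each $i$, the elements
\[ \sum_{\gamma\in G_{K_0}/G_K}\gamma(e_i\,\xi_{\gamma^{-1}\p})\in A^+/\p \]
satisfy the assumptions of the lemma for $A_0$ and the norm of $\delta$. So they come from an element $\theta_i\in K_0^{\perf}$, and $\xi:=\sum_i\theta_ie_i^*$ has the required property.
\end{proof}

We now finish the proof of Theorem \ref{main}. Choose the maps $\sigma_{\p}$ as in Lemma \ref{compat} (3). Let $a\in A_1^+$, and pass to corresponding finite extensions of $K_1$ and $K_2$ such that the first contains $a$. Lemma \ref{compat} (2) applies to these extensions, and the powers of $F$ in it are trivial because the $\sigma_{\p}$ agree on $\ol k_1$. So the family $(\sigma_{\p}(a))$ satisfies the assumptions of Lemma \ref{glue}, with $\delta$ any non-zero element vanishing on the singular locus. Hence there is a unique $\sigma(a)\in\ol K_2$ which reduces to $\sigma_{\p}(a)$ at $\p'$ for almost all $\p$.

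The map $\sigma$ is an injective $\Phi$-equivariant ring homomorphism, so it extends to $\ol K_1\to\ol K_2$. The same construction for $\Phi^{-1}$ and the maps $\sigma_{\p}^{-1}$ gives its inverse. By Schmidt's theorem, $\sigma$ carries each $w\in\cV(K_1)$ to $w'$. Since $A^+$ is the intersection of the valuation rings in $\cV(K)$, we have $\sigma(A_1^+)=A_2^+$. Taking invariants gives $\sigma(A_1^{\perf})=A_2^{\perf}$, and the uniqueness is Lemma \ref{unique}. \qed

\end{document}
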